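\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\vev}[1]{\langle #1\rangle}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\ew}{\bar\epsilon_w}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\head}[1]{\medskip\par{\bf #1}}
\begin{document}

\centerline{\LARGE Any Friction Steepens the Direct Cascade}
\bigskip
\centerline{\LARGE of 2d Forced Turbulence.}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent Abstract.\\
We study the two-dimensional Navier--Stokes equation in a periodic box, with
linear friction and a smooth force which is white in time. For every non-zero
friction, and uniformly in the viscosity, we prove that the stationary velocity
is Lipschitz and that the vorticity is H\"older continuous with a non-random
exponent $h>0$. In almost every realization the energy spectrum is
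$O(k^{-3-2h})$, the third order structure function is $O(r^{3+2h})$ and the
enstrophy dissipation is $O(\nu^h)$. For ensemble averages we prove a slower
decay, with constants independent of the box. It gives a rate of convergence of
the one point vorticity distribution to a gaussian.
\vskip 1cm

In Kraichnan's theory \cite{K67}, enstrophy travels to small scales at a constant
rate and builds a $k^{-3}$ energy spectrum. Bernard \cite{B} asked what becomes of
this cascade under linear friction and described two scenarios. In the one he
favoured, the enstrophy dissipation disappears with the viscosity and the
vorticity at one point is gaussian. An exponent $\xi_2>0$ then governs the small
scales:
\begin{equation}
\vev{(\delta\om)^2}\sim r^{2\xi_2},\qquad E(k)\sim k^{-3-2\xi_2},\qquad
\vev{(\delta u)^3}\sim r^{3+2\xi_2}. \label{scen}
\end{equation}
The absence of dissipation, which he supported by a one loop computation, has
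since been proved. The power laws (\ref{scen}) were an ansatz. In this Letter we
derive them from the equation, as upper bounds valid in almost every realization,
however weak the friction is. The mechanism is the following. Recently injected
vorticity has not had time to produce a large strain. Older vorticity produces a
strain at most linear in the strain it has undergone, and friction makes the
coefficient small. Together these two facts bound the velocity gradient.

\head{A few known results.}
Nam, Ott, Antonsen and Guzdar \cite{Nam} and Boffetta, Celani, Musacchio and
Vergassola \cite{Bof} observed the steepening numerically. They explained it by
treating the vorticity as a passive scalar of finite lifetime \cite{Ch,NLH} in a
flow assumed to be smooth. Constantin and Ramos \cite{CR} proved that the mean
enstrophy dissipation tends to zero with the viscosity for a steady force, and
Bessaih and Ferrario \cite{BF14} proved it for the random force used below. Both
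proofs go by compactness and give no rate. At zero viscosity and arbitrary
friction, one knows invariant measures on bounded vorticities \cite{BF20} and
attractors with velocity in $W^{1,p}$, $p<\infty$ \cite{CIZ}. Bai, Feng and Zhao
\cite{BFZ} recently bounded the vorticity gradient uniformly in time, for a
bounded random force and a sufficiently large friction.

The difficulty at weak friction is that a bounded vorticity only gives a
log-Lipschitz velocity. H\"older exponents may then decay exponentially in time
\cite{Y,BC}, and the regularity which is propagated without loss is weaker than
any power of $k$ \cite{DMS}. To our knowledge, neither a Lipschitz bound on the
velocity nor a positive exponent for the vorticity was known uniformly in time and
viscosity at arbitrary friction, even for a steady force.

\head{The model.}
The fluid fills a periodic square of side $L_0$. The vorticity $\om$ and the
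incompressible velocity $u$ have zero mean, and
\begin{equation}
d\om+\big(u\cdot\nabla\om+\tau^{-1}\om-\nu\nabla^2\om\big)\,dt=dW .\label{ns}
\end{equation}
Here $W$ is a Wiener process with $\E\,W(x,t)W(y,t)=|t|\,G(x-y)$, and $G$ is
smooth with zero mean. The enstrophy injection rate $\ew$, the injection length
$L\le L_0/2\pi$, the friction length $l_f$ and the coupling $g$ are defined by
\[
G(0)=2\ew,\qquad -\nabla^2G(0)=G(0)/L^2,\qquad l_f=(\nu\tau)^{1/2},\qquad
g=\tau^3\ew .
\]
Weak friction means large $g$. We assume $0\le l_f\le L$, so $\nu=0$ is allowed.
We choose units in which $\tau=L_0=1$. Then $\ew=g$, $\nu\le1$, and all distances
on the torus are less than one.

A {\it stationary state} is a non-anticipating solution of (\ref{ns}) for
$t\in\mathbb R$, bounded on bounded time intervals, which is stationary jointly
with the increments of $W$. See \cite{BF14,BF20} for the construction of
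stationary solutions. For $\nu>0$ they are smooth in $x$. We assume neither
uniqueness nor ergodicity. The bracket $\vev{\cdot}=\E\int dx$ is the average over
realizations and positions.

\head{The results.}
The main result concerns individual realizations at a given time.

\smallskip\noindent{\bf Theorem 1.} {\it For every $g>0$ there are a number $h>0$
and almost surely finite random variables $\La$, $R$, which are functions of the
force alone, such that for every $\nu$ and every stationary state, almost surely,
\begin{equation}
\|\nabla u\|_\infty\le\La,\qquad |\om(x)-\om(y)|\le R\,|x-y|^h,\qquad
\nu\|\nabla\om\|_\infty^2\le R^2\nu^{h}. \label{main}
\end{equation}
Moreover, for all $p\ge1$ and with constants depending only on $p$ and $G/G(0)$,
\begin{equation}
\E\La^p\le (2+g)^{C_p(1+g)},\qquad h\ge(2+g)^{-C(1+g)} . \label{size}
\end{equation}}

The bounds corresponding to (\ref{scen}) are deduced in
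eqs.~(\ref{spec})--(\ref{S3}). The next two results do not depend on the size of
the box. Let $\delta\om$ be an increment over a distance $r$, and let $\Pi(r^2)$
be the mean enstrophy flux through the scale $r$, defined in (\ref{bal}).

\smallskip\noindent{\bf Theorem 2.} {\it There are absolute constants $c,C>0$ such
that, with
\[
\Psi(r)=\exp\Big[-c\Big(\frac{\log(L/r)}{1+\sqrt g}\Big)^{2/5}\Big],
\]
every stationary state satisfies, for $0<r\le L$,
\begin{equation}
\vev{(\delta\om)^2}\le Cg\,\Psi(r),\qquad |\Pi(r^2)|\le Cg\,\Psi(r),\qquad
\nu\vev{|\nabla\om|^2}\le Cg\,\Psi(l_f). \label{mean}
\end{equation}
The law of $\om$ under $\vev{\cdot}$ is within $C\Psi(l_f)$, in total variation,
of the centered gaussian of variance $g$.}

\smallskip\noindent{\bf Theorem 3.} {\it Let $\nu=0$, and let $h_{\rm loc}(x)$ be
the supremum of the $\beta\le1$ such that $\om(y)-\om(x)=O(|y-x|^\beta)$ as
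$y\to x$. In every stationary state, $\vev{h_{\rm loc}}\ge 2/(2+\sqrt g)$.}

\head{The force and the maximum of the vorticity.}
We begin the proof of Theorem 1 with a classical estimate. Let
$\mu(r)=\sup_{|x-y|\le r}|\om(x)-\om(y)|$. The Biot--Savart kernel obeys
$|K(z)|\le C/|z|$ and $|\nabla K(z)|\le C/|z|^2$, so
$\|u\|_\infty\le C\|\om\|_\infty$. Write
$u(x)-u(y)=\int[K(x-z)-K(y-z)]\,(\om(z)-\om(x))\,dz$ and split the integral at
$|z-x|=2d$, where $d=|x-y|$. This gives
\begin{equation}
|u(x)-u(y)|\le C d\,\Big(\|\om\|_\infty+\int_d^1\mu(r)\frac{dr}r\Big)
\le C\|\om\|_\infty\, d\log(e/d). \label{BS}
\end{equation}

Next we cut the force into small steps, as is done for rough paths in
\cite{CLL}. Let $|\cdot|_3$ be the $C^3$ norm in space and $\delta_0$ a small
absolute constant. In each interval $I_j=[j,j+1]$, start at time $j$ and place a
node whenever $W$ has moved by $\delta_0$ in this norm since the previous node.
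Place a last node at $j+1$. The numbers $N_j\ge1$ of steps are independent and
identically distributed.

By Brownian scaling, complete steps have durations $\delta_0^2T_i/g$, where the
$T_i>0$ are independent with a common law depending only on $G/G(0)$. Hence
$\PP(N_j>n)\le e^{zg/\delta_0^2}(\E e^{-zT_1})^n$ for all $z>0$. Given
$\theta>0$, choose $z$ with $\E e^{-zT_1}\le e^{-\theta-1}$. Summing over $n$, we
find $\E e^{\theta N_j}\le e^{C_\theta(1+g)}$. Define
\[
M_j=\sum_{i\ge0}e^{-i/2}N_{j-i},\qquad Q_{j,n}=\sum_{i=0}^nM_{j-i}.
\]
Note that $M_j\ge1$ and $M_{j-n}\le e^{n/2}M_j$. We have
$Q_{j,n}=\sum_i c_iN_{j-i}$ with $0\le c_i\le3$ and $\sum c_i\le3(n+1)$.
Independence and Jensen's inequality therefore give
\begin{equation}
\E\, e^{\theta Q_{j,n}}\le\big(\E e^{3\theta N_0}\big)^{n+1}
\le e^{C_\theta(1+g)(n+1)}. \label{expQ}
\end{equation}

Let $\widetilde W$ interpolate $W$ linearly between the nodes, and put
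$w=W-\widetilde W$. Then $|w|_3\le2\delta_0$ and
$\int_{I_j}|\partial_t\widetilde W|_3\,dt\le\delta_0N_j$. In each realization,
$\chi=\om-w$ solves
\[
\partial_t\chi+u\cdot\nabla\chi+\chi-\nu\nabla^2\chi=f,\qquad
f=\partial_t\widetilde W-u\cdot\nabla w-w+\nu\nabla^2w .
\]
Fix the realization and a time $t$. Let $X_s(x)$ be the backward trajectory,
$dX_s=-u(X_s,t-s)\,ds+\sqrt{2\nu}\,dB_s$ with $X_0=x$, where $B$ is an auxiliary
Brownian motion. It is unique by (\ref{BS}). The Feynman--Kac formula reads
\begin{equation}
\chi(x,t)=e^{-T}\E_B\,\chi(X_T,t-T)+\int_0^Te^{-s}\,\E_B f(X_s,t-s)\,ds .
\label{FK}
\end{equation}
For $\nu=0$ this is the usual Lagrangian representation of bounded solutions,
valid for almost every $x$ \cite{BC}.

We fix $\delta_0$ so small that
$\|f\|_\infty\le|\partial_t\widetilde W|_3+\frac12\|\chi\|_\infty+1$. Then
(\ref{FK}) and Gronwall's lemma give
\[
\|\chi(t)\|_\infty\le e^{-(t-t_0)/2}\|\chi(t_0)\|_\infty
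+\int_{t_0}^te^{-(t-t')/2}\big(|\partial_t\widetilde W(t')|_3+1\big)\,dt' .
\]
By stationarity, the first term tends to zero almost surely along some sequence
$t_0\to-\infty$. Using (\ref{BS}) for the H\"older norm of $u$, we conclude that
\begin{equation}
\sup_{t\in I_j}\|\om(t)\|_\infty\le CM_j,\qquad
\int_{I_j}\|f\|_{C^{1/2}}\,dt\le CM_j . \label{sup}
\end{equation}
We may now take $T=\infty$ in (\ref{FK}). For $\nu=0$ we use the resulting formula
to define $\chi$ at every point.

\head{Boundedness of the velocity gradient.}
Let $t\in I_j$. Drive two trajectories with the same $B$. The noise cancels in
their distance $d_s$, so $|\dot d_s|$ is at most the difference of their
velocities, whatever $\nu$ is. Let $D_n(r)\le1$ be the supremum of $d_s$ over $B$,
over pairs initially within distance $r$, and over the $s\ge0$ with $t-s\ge j-n$.
When $t-s\in I_{j-n}$ we have $e^{-s}\le e^{1-n}$. So (\ref{FK}), (\ref{sup}) and
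$M_{j-n}\le e^{n/2}M_j$ give, at time $t$,
\begin{equation}
\mu(r)\le Cr+CM_j\sum_{n\ge0}e^{-n/2}D_n(r)^{1/2}. \label{mod}
\end{equation}

We do not yet know that $u$ is Lipschitz, so we introduce a cutoff $0<\rho<1/2$:
\[
S_j=\sup\Big\{\frac{|u(x,t)-u(y,t)|}{|x-y|}:\ |x-y|\ge\rho,\ t\in I_j\Big\},
\qquad \widehat S_j=\sup_{i\ge0}e^{-i/4}S_{j-i}.
\]
By (\ref{BS}), $S_j\le CM_j\log(e/\rho)$. Since
$\E\sum_ie^{-i/4}M_{j-i}<\infty$, $\widehat S_j$ is almost surely finite.

There are two bounds on $D_n$:
\begin{equation}
D_n(r)\le e\,r^{\exp(-CQ_{j,n})},\qquad\quad
D_n(r)\le r\exp\Big(\sum_{i=0}^nS_{j-i}\Big)\quad\hbox{for } r\ge\rho .
\label{two}
\end{equation}
The first is Yudovich's \cite{Y}: by (\ref{BS}), the logarithmic derivative of
$\log(e/d_s)$ is at least $-C\|\om\|_\infty$. The second holds because
$\dot d_s\le S_{j-i}\,d_s$ whenever $d_s\ge\rho$ and $t-s\in I_{j-i}$. Now
\[
\int_0^1 r^{\gamma/2}\,\frac{dr}r=\frac2\gamma,\qquad
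\int_0^1\min(1,re^{\sigma})^{1/2}\,\frac{dr}r=\sigma+2 .
\]
Inserting (\ref{mod}) in the first inequality of (\ref{BS}), and taking for each
$n$ the better of the bounds (\ref{two}), we obtain the key inequality
\begin{equation}
S_j\le CM_j\sum_{n\ge0}e^{-n/2}\,
\min\Big\{e^{CQ_{j,n}},\ 1+\sum_{i=0}^nS_{j-i}\Big\}. \label{key}
\end{equation}
The second entry is linear in the accumulated strain, as in Vishik's logarithmic
estimate \cite{V}. At weak friction neither entry suffices alone: the first gives
a divergent series, and the second gives a coefficient larger than one. We use the
first for $n\le n_j$ and the second for $n>n_j$.

Since $\sum_{i\le n}S_{j-i}\le5e^{n/4}\widehat S_j$, the terms with $n>n_j$
contribute at most $C_1M_je^{-n_j/4}(1+\widehat S_j)$, for some $C_1\ge1$. Choose
$n_j=\lceil4\log(2C_1M_j)\rceil$. As $Q_{j,n}\ge M_j\ge1$, there is a $C_2\ge1$
such that
\[
S_j\le A_j+\tfrac12\widehat S_j,\qquad A_j=\exp(C_2Q_{j,n_j}).
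\]
Write this at index $j-i$, multiply by $e^{-i/4}$, and use
$e^{-i/4}\widehat S_{j-i}\le\widehat S_j<\infty$. Taking the supremum over $i$
gives
\[
\widehat S_j\le\La_j:=2\sup_{i\ge0}e^{-i/4}A_{j-i}.
\]
The right side depends only on the $N$'s. Letting $\rho\to0$, we get
$\|\nabla u(t)\|_\infty\le\La_j$ on $I_j$. Note that $\La_j\ge M_j$ and
$\La_{j-1}\le2\La_j$.

It remains to bound the moments. If $n_0=n$, then $M_0>ce^{n/4}$. By (\ref{expQ})
this has probability at most $\exp(C(1+g)-ce^{n/4})$. The Cauchy--Schwarz
inequality and (\ref{expQ}) give
\[
\E A_0^p\le\sum_{n\ge0}\PP(n_0=n)^{1/2}\big(\E e^{2pC_2Q_{0,n}}\big)^{1/2}
\le\sum_{n\ge0}\exp\Big(C_p(1+g)(n+1)-\frac c2e^{n/4}\Big).
\]
For $n\ge8\log(C_p'(1+g))$ we have $e^{n/4}\ge C_p'(1+g)(n+1)/8$. If $C'_p$ is
large, these terms are below $e^{-n}$. The remaining terms sum to at most
$(2+g)^{C_p''(1+g)}$. Since $\E\La_0^p\le2^p\sum_ie^{-pi/4}\,\E A_0^p$, the first
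bound of (\ref{size}) follows.

\head{H\"older continuity and local dissipation.}
Set $h=1/(4\,\E\La_0)\le1/4$, which satisfies (\ref{size}). The second bound of
(\ref{two}) now holds for all $r$, with $\La$ in place of $S$. Since
$D_n^{1/2}\le D_n^h$, eq.~(\ref{mod}) gives $\mu(r)\le R_jr^h$ on $I_j$, with
\[
R_j=CM_j\sum_{n\ge0}\exp\Big(-\frac n2+h\sum_{i=0}^n\La_{j-i}\Big)\ge1 .
\]
The sequence $\La_j$ is a shift-covariant function of independent identically
distributed variables, hence ergodic. By Birkhoff's theorem
$\frac hn\sum_{i\le n}\La_{j-i}\to\frac14$, so $R_j<\infty$ almost surely. We also
record, from the definition of $f$ and from Schauder's estimate,
\begin{equation}
\int_{I_j}\|\nabla f\|_\infty\,dt\le C\La_j,\qquad
|\nabla u(x,t)-\nabla u(y,t)|\le C_hR_j|x-y|^h\quad(t\in I_j). \label{schauder}
\end{equation}

Now let $\nu>0$, and differentiate (\ref{FK}) with $T=1$. The Jacobian
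$J_s=\nabla X_s$ obeys $|J_s|\le e^{2\La_j}$ for $s\le1$. The integral term thus
has a gradient at most $C\La_je^{2\La_j}$. For the first term, put
$\phi=\chi(\cdot,t-1)$ and use the Bismut--Elworthy--Li formula \cite{EL}:
\[
\nabla\,\E_B\phi(X_1)=\frac1{\sqrt{2\nu}}\,
\E_B\Big[\big(\phi(X_1)-\phi(X^0_1)\big)\int_0^1J_s^{\sf T}dB_s\Big].
\]
Here $X^0$ is the trajectory with $B=0$. The constant $\phi(X_1^0)$ may be
subtracted because the stochastic integral has zero mean. Gronwall's lemma gives
$|X_1-X_1^0|\le e^{2\La_j}\sqrt{2\nu}\,\sup_{s\le1}|B_s|$, and $\phi$ has H\"older
constant at most $CR_{j-1}$. By Cauchy--Schwarz,
\[
\|\nabla\om(t)\|_\infty\le Ce^{4\La_j}R_{j-1}\,\nu^{(h-1)/2}.
\]
Theorem 1 follows, with $\La=\La_j$ and $R=\max(R_j,\,Ce^{4\La_j}R_{j-1})$.
\hfill$\Box$

\head{Two and three point functions.}
Theorem 1 gives $\vev{|\delta u|^p}\le r^p\,\E\La^p$ for all $p\ge1$, uniformly in
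$\nu$. Thus no velocity structure function exceeds normal scaling, even by a
logarithm. We now fix a realization and look at the corrections. An overline
denotes the average over the position and over the direction of the separation.

Average $\int(\om(x+y)-\om(x))^2dx\le R^2|y|^{2h}$ over a centered gaussian vector
$y$ of covariance $k^{-2}{\rm Id}$. This gives
$\sum_q(1-e^{-|q|^2/2k^2})|\hat\om_q|^2\le CR^2k^{-2h}$. The spectrum, averaged
over an octave, therefore satisfies
\begin{equation}
E(k):=\frac1{2k}\sum_{k\le|q|<2k}|\hat u_q|^2\le CR^2\,k^{-3-2h}. \label{spec}
\end{equation}
The radial Laplacian of $\overline{|\delta u|^2}$ equals
$2\overline{\om^2}-\overline{(\delta\om)^2}$. Integrating twice from $r=0$,
\begin{equation}
0\le\tfrac12\overline{\om^2}\,r^2-\overline{|\delta u|^2}\le\tfrac14R^2\,r^{2+2h}.
\label{S2}
\end{equation}

For the third order, let $e$ be a unit vector and $a=e\cdot(\nabla u)e$. The
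longitudinal increment is $\delta u_\parallel=rm$, where $m$ is the mean of $a$ on
the segment $[x,x+re]$. On this segment, $a^3-m^3$ has the same mean as
$(a-m)^2(a+2m)$. The latter is bounded by $C_h\La R^2r^{2h}$, by (\ref{schauder}).
Hence $\int m^3dx$ differs from $\int a^3dx$ by at most this amount. By
incompressibility, $a$ changes sign when $e$ is turned by a right angle, so
$\overline{a^3}=0$. Therefore
\begin{equation}
\big|\overline{(\delta u_\parallel)^3}\big|\le C_h\La R^2\,r^{3+2h}. \label{S3}
\end{equation}
Eqs.~(\ref{spec})--(\ref{S3}) are the laws proposed in \cite{B}, in the form of
inequalities, with $h$ in the place of $\xi_2$.

\head{Bounded forces.}
Suppose instead that $dW=F\,dt$, where $F$ has zero mean and
$\int_{I_j}\|F\|_{C^1}dt\le N$ for all $j$ and some $N\ge1$. This covers steady
forces and the random forces of \cite{BFZ}. The proof of Theorem 1 applies, with
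$w=0$ and $N_j=N$, to every solution which is bounded on the whole time axis. Now
$\La\le(1+N)^{CN}$, $h=1/(4\La)$ and $R$ are constants depending only on $N$.

The set of these solutions, which for a steady force makes up the global
attractor, is thus bounded in $C^h$, uniformly in $0\le\nu\le1$ and for any
friction. In this case the power laws (\ref{main}) and (\ref{spec})--(\ref{S3})
also hold for time averages and ensemble averages.

\head{One point statistics.}
We return to the white force and prove Theorem 2. From here to the end of that
proof, all constants are absolute and $\|\cdot\|_p$ is the $L^p$ norm for
$\vev{\cdot}$. All moments of $\om$ are finite by (\ref{sup}). For
$\varphi\in C^2$ with $\varphi''$ of polynomial growth,
\begin{equation}
g\vev{\varphi''(\om)}-\vev{\om\varphi'(\om)}=\nu\vev{\varphi''(\om)|\nabla\om|^2}.
\label{ito}
\end{equation}
For $\nu>0$ this is It\^o's formula for $\int\varphi(\om)dx$ together with
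stationarity, as in \cite{B,BF14}.

For $\nu=0$ the right side is read as zero, and we argue as follows. Along a
forward trajectory $Y_t$, the It\^o--Wentzell formula gives
$d\om=-\om\,dt+W(Y_t,dt)$. The last term is the differential of a continuous
martingale with bracket $G(0)t=2gt$, that is, of a Brownian motion. So
$\om(Y_t,t)$ is an Ornstein--Uhlenbeck process, and its law tends to the gaussian
of variance $g$. If $Y_0$ is uniformly distributed, incompressibility and
stationarity show that this law is at all times the law of $\om$ under
$\vev{\cdot}$. That law is therefore gaussian, which is (\ref{ito}).

Taking even powers for $\varphi$ gives $\vev{\om^2}+\nu\vev{|\nabla\om|^2}=g$ and
$\vev{\om^{2n}}\le(2n-1)g\vev{\om^{2n-2}}$. Hence
\begin{equation}
\|\om\|_p\le C\sqrt{pg},\qquad p\ge2. \label{subg}
\end{equation}
Eq.~(\ref{ito}) also lends itself to Stein's method. Let $H$ be continuous with
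values in $[0,1]$, and let $H_0$ be its mean for the gaussian of variance $g$. The
equation $g\varphi''(y)-y\varphi'(y)=H(y)-H_0$ has a solution with
$|\varphi''|\le2/g$ \cite{CGS}. The total variation distance to the gaussian is
thus at most $2\nu\vev{|\nabla\om|^2}/g$, and only (\ref{mean}) remains to be
proved.

\head{The mean enstrophy flux.}
We estimate the flux by a square function, an idea used for transport equations in
\cite{MS,DMS}. Write $\om_s=e^{s\nabla^2}\om$, and similarly for other fields.
Stationarity of $\vev{\om_s^2}$ gives
\begin{equation}
\vev{\om_s^2}+\nu\vev{|\nabla\om_s|^2}+\Pi(s)=g_s,\qquad
\Pi(s)=-\vev{\nabla\om_s\cdot[(u\om)_s-u_s\om_s]}, \label{bal}
\end{equation}
where $g_s=\frac12G_{2s}(0)$. By the definition of $L$, $0\le g-g_s\le2gs/L^2$.
Subtracting (\ref{bal}) from the unfiltered balance, we get
\begin{equation}
\Pi(s)+g-g_s=g\,\Phi(s),\qquad
\Phi(s):=\frac1g\sum_q(1+\nu|q|^2)(1-e^{-2s|q|^2})\,\E|\hat\om_q|^2 . \label{Phi}
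\end{equation}
The function $\Phi$ is increasing, with values in $[0,1]$.

Differentiating $e^{(s-\theta)\nabla^2}(u_\theta\om_\theta)$ in $\theta$ yields the
known identity \cite{IO,J}
\[
(u\om)_s-u_s\om_s
=2\int_0^se^{(s-\theta)\nabla^2}(\partial_iu_\theta\,\partial_i\om_\theta)\,d\theta .
\]
Put $U=\sup_\theta|\nabla u_\theta|$, $b(\theta)=|\nabla\om_\theta|$ and
$\Gamma(s)=\int_0^sb(\theta)^2d\theta$. Since the heat operator is symmetric,
$|\Pi(s)|\le2\int_0^s\vev{U\,b(2s-\theta)\,b(\theta)}\,d\theta$. We integrate over
the scales $s'\le s$, change variable to $\theta'=2s'-\theta$, and apply Hilbert's
inequality:
\begin{equation}
\int_0^s|\Pi(s')|\frac{ds'}{s'}
\le\Big\langle U\int_0^{2s}\!\!\int_0^{2s}
\frac{b(\theta)b(\theta')}{\theta+\theta'}\,d\theta\,d\theta'\Big\rangle
\le\pi\vev{U\,\Gamma(2s)}. \label{hilb}
\end{equation}

We need three classical inequalities on the torus \cite{St}. For $p\ge2$, they are
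the maximal inequality $\|U\|_p\le C\|\nabla u\|_p$, the Calder\'on--Zygmund
inequality $\|\nabla u\|_p\le Cp\|\om\|_p$, and the Littlewood--Paley inequality
$\|\Gamma(\infty)\|_2\le C\|\om\|_4^2$. With (\ref{subg}) they give
$\|U\|_p\le Cp^{3/2}\sqrt g$ and $\|\Gamma(2s)\|_2\le Cg$. In addition,
\[
\|\Gamma(2s)\|_1=\tfrac12\sum_q(1-e^{-4s|q|^2})\,\E|\hat\om_q|^2\le g\,\Phi(s).
\]
H\"older's inequality reads
$\vev{U\Gamma}\le\|U\|_p\|\Gamma\|_1^{1-2/p}\|\Gamma\|_2^{2/p}$. So (\ref{Phi})
and (\ref{hilb}) give a closed inequality, valid for all $p\ge2$:
\begin{equation}
\int_0^s\Phi(s')\frac{ds'}{s'}\le C\sqrt g\;p^{3/2}\,\Phi(s)^{1-2/p}+\frac{2s}{L^2}.
\label{closed}
\end{equation}

We construct scales $s_n\le L^2e^{-n}$ with $\Phi(s_n)\le e^{-n}$, starting from
$s_0=L^2$. Given $s_n$, take $s=s_n$ and $p=n+2$ in (\ref{closed}). The right side
is at most $C_3(1+\sqrt g)(n+2)^{3/2}e^{-n}$, with $C_3\ge1$. The left side is at
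least $\ell\,\Phi(s_ne^{-\ell})$ for any $\ell>0$. We may therefore take
$s_{n+1}=s_ne^{-\ell}$ with $\ell=eC_3(1+\sqrt g)(n+2)^{3/2}$. Summing,
$\log(L^2/s_n)\le C(1+\sqrt g)n^{5/2}$. Since $\Phi$ is increasing, it follows
that $\Phi(r^2)\le e\Psi(r)$ for $r\le L$, with a suitable $c\le1$.

The three bounds (\ref{mean}) now follow. First,
$\min(4,y)\le5(1-e^{-2y})$ gives $\vev{(\delta\om)^2}\le5g\Phi(r^2)$. Second,
(\ref{Phi}) and $r^2/L^2\le e\Psi(r)$ bound the flux. Third,
$y\le(1+y)(1-e^{-2y})$ with $y=\nu|q|^2$ gives
$\nu\vev{|\nabla\om|^2}\le g\Phi(l_f^2)$. \hfill$\Box$

\head{The exponent at a typical point.}
The exponent $h$ has to hold at the worst point of the box. At a typical point we
can justify, as an inequality, the relation between exponent and stretching rate
proposed in \cite{NLH,Nam}. This will prove Theorem 3.

Let $\nu=0$ and $t=0$. Let $\pm\kappa$, with $\kappa\ge0$, be the eigenvalues of
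the symmetric part of $\nabla u$. Then $\vev{\kappa^2}=\vev{\om^2}/4=g/4$. The
flow preserves area, so $\kappa(X_s(x),-s)$ is a stationary process under
$\vev{\cdot}$. By Birkhoff's theorem its time average converges almost everywhere
to some $\lambda(x)$, with $\vev\lambda=\vev\kappa\le\sqrt g/2$.

Fix $\varepsilon>0$. By (\ref{schauder}), during $I_j$ the variation of $\kappa$
over a distance $r_0$ is at most $o_j=\min(2\La_j,C_hR_jr_0^h)$. By dominated
convergence we may choose $r_0<1/2$ with $\E o_0<\varepsilon$. The sequence $o_j$
is ergodic, so its time average is less than $\varepsilon$.

Consider trajectories starting at $x$ and at a point $y$ at distance $r$. As long
as $d_s\le r_0$, we have $\dot d_s\le(\kappa(X_s(x),-s)+o_j)\,d_s$ for
$-s\in I_j$. Thus $d_s\le C'r\,e^{(\lambda+2\varepsilon)s}$ until $d_s$ first
reaches $r_0$. Here $C'$ depends on $x$, $\varepsilon$ and the realization, but
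not on $y$. Since $d_s\le1$, the same bound holds for all $s$ with $C'/r_0$ in
place of $C'$. For $0<\beta\le1$ we have $d_s\le d_s^\beta$, so (\ref{FK}) and
(\ref{schauder}) give
\[
|\om(x)-\om(y)|\le
C''r^\beta\sum_{n\ge0}\La_{-n}\,e^{-n+\beta(\lambda+2\varepsilon)n}.
\]
Since $\E\La_0<\infty$, $\La_{-n}=o(n)$ almost surely. The series therefore
converges when $\beta(\lambda+2\varepsilon)<1$. Letting $\varepsilon\to0$,
\[
h_{\rm loc}(x)\ge\min\big(1,1/\lambda(x)\big)\ge\frac1{1+\lambda(x)} .
\]
Jensen's inequality gives
$\vev{h_{\rm loc}}\ge1/(1+\vev\lambda)\ge2/(2+\sqrt g)$. \hfill$\Box$

\head{The frictionless limit and open questions.}
Theorem 2 allows the friction, the viscosity and the size of the box to vary
together. The fraction of the injected enstrophy which is dissipated by viscosity
tends to zero, and $\om/\sqrt{\tau\ew}$ becomes gaussian, as soon as
\[
\log(L/l_f)\gg1+(\tau^3\ew)^{1/2}.
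\]
Likewise, a flux larger than $\ew/2$ can only occur at scales with
$\log(L/r)\le C(1+\sqrt g)$. A heuristic argument suggests that this threshold is
the right one. In Kraichnan's logarithmically corrected spectrum \cite{K71}, the
scales between $r$ and $L$ hold an enstrophy of order $(\ew\log(L/r))^{2/3}$. This
exhausts the available amount $\tau\ew$ when $\log(L/r)\sim\sqrt g$.

All our bounds are one-sided. They do not determine $\xi_2$, and they neither
prove nor exclude the behaviour $\xi_2\sim g^{-1/3}$ proposed in \cite{B}. The
lower bound (\ref{size}) on $h$ is presumably far from the true exponent. Finally,
for the white force we have not shown that $\E R^2$ is finite. The power laws are
thus proved for almost every realization of the white force, and also in the mean
for bounded forces. For ensemble averages with the white force, the decay we have
proved is the slower one of Theorem 2.

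\begin{thebibliography}{99}\small
\bibitem{K67} R.H. Kraichnan, Phys. Fluids 10 (1967) 1417.
\bibitem{B} D. Bernard, Europhys. Lett. 50 (2000) 333; chao-dyn/9904034.
\bibitem{Nam} K. Nam, E. Ott, T.M. Antonsen and P.N. Guzdar, Phys. Rev. Lett. 84
(2000) 5134.
\bibitem{Bof} G. Boffetta, A. Celani, S. Musacchio and M. Vergassola, Phys. Rev. E
66 (2002) 026304.
\bibitem{Ch} M. Chertkov, Phys. Fluids 10 (1998) 3017.
\bibitem{NLH} Z. Neufeld, C. L\'opez and P.H. Haynes, Phys. Rev. Lett. 82 (1999)
2606.
\bibitem{CR} P. Constantin and F. Ramos, Commun. Math. Phys. 275 (2007) 529.
\bibitem{BF14} H. Bessaih and B. Ferrario, Nonlinearity 27 (2014) 1;
arXiv:1212.0509.
\bibitem{BF20} H. Bessaih and B. Ferrario, Commun. Math. Phys. 377 (2020) 531;
arXiv:1909.00424.
\bibitem{CIZ} V.V. Chepyzhov, A.A. Ilyin and S.V. Zelik, arXiv:1511.03873.
\bibitem{BFZ} R. Bai, C. Feng and H. Zhao, arXiv:2606.29352.
\bibitem{Y} V.I. Yudovich, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963) 1032.
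\bibitem{BC} H. Bahouri and J.-Y. Chemin, Arch. Rational Mech. Anal. 127 (1994)
159.
\bibitem{DMS} N. De Nitti, D. Meyer and C. Seis, arXiv:2403.13691.
\bibitem{CLL} T. Cass, C. Litterer and T. Lyons, Ann. Probab. 41 (2013) 3026.
\bibitem{V} M. Vishik, Arch. Rational Mech. Anal. 145 (1998) 197.
\bibitem{EL} K.D. Elworthy and X.-M. Li, J. Funct. Anal. 125 (1994) 252.
\bibitem{CGS} L.H.Y. Chen, L. Goldstein and Q.-M. Shao, {\it Normal Approximation
by Stein's Method}, Springer (2011), ch.~2.
\bibitem{MS} D. Meyer and C. Seis, arXiv:2203.10860.
\bibitem{IO} P. Isett and S.-J. Oh, Trans. Amer. Math. Soc. 368 (2016) 6519.
\bibitem{J} P.L. Johnson, Phys. Rev. Lett. 124 (2020) 104501.
\bibitem{St} E.M. Stein, {\it Singular Integrals and Differentiability Properties
of Functions}, and {\it Topics in Harmonic Analysis Related to the
Littlewood--Paley Theory}, Princeton University Press (1970).
\bibitem{K71} R.H. Kraichnan, J. Fluid Mech. 47 (1971) 525.
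\end{thebibliography}

\end{document}
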